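\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathscr B}
\newcommand{\G}{\mathscr G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
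\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\diag}{diag}

\title[Complemented subspaces of $c_0(\ell_1)\oplus\ell_1(c_0)$]
{A classification of the complemented subspaces of $c_0(\ell_1)$, $\ell_1(c_0)$ and their direct sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine all complemented subspaces of $c_0(\ell_1)$, of $\ell_1(c_0)$ and of
\[
 X=c_0(\ell_1)\oplus\ell_1(c_0).
\]
Up to isomorphism, each of the first two spaces has exactly six infinite-dimensional complemented subspaces. This removes the hypothesis of an unconditional basis from the classification of Bourgain, Casazza, Lindenstrauss and Tzafriri. For $X$ the answer depends on the scalar field. The real space has thirteen such subspaces, all with unconditional bases. The complex space has, in addition, one space $Y_n$ for each nonzero integer $n$. These satisfy $Y_m\oplus Y_n\cong Y_{m+n}$ and $\overline{Y_n}\cong Y_{-n}$, where $Y_0=X$, and none of them has an unconditional basis. It follows that the real space $X$ has a countable infinity of complex structures. For sums of greater depth, we show that the validity of the Schroeder--Bernstein theorem is governed by Bott periodicity.
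\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The \emph{classification problem} for a Banach space asks for a list of its complemented subspaces up to isomorphism. Pe\l czy\'nski \cite{Pel} solved it for $c_0$ and for $\ell_p$, $1\leq p<\infty$. Edelstein and Wojtaszczyk \cite{EW} solved it for finite direct sums of these spaces.

Among the simplest infinite sums are $c_0(\ell_1)$ and $\ell_1(c_0)$. Bourgain, Casazza, Lindenstrauss and Tzafriri \cite{BCLT} proved in 1985 that each has a unique normalised unconditional basis, up to equivalence and permutation. They also described the infinite-dimensional complemented subspaces \emph{which have an unconditional basis}. There are six in each case, and the lists involve
\[
 F=\Bigl(\bigoplus_{n=1}^\infty\ell_1^n\Bigr)_{c_0}
 \qquad\text{and}\qquad
 G=\Bigl(\bigoplus_{n=1}^\infty\ell_\infty^n\Bigr)_{\ell_1}.
\]
The operators on $F$ were later studied by Laustsen, Odell, Schlumprecht and Zs\'ak \cite{LOSZ}, and those on $G$ by Leung \cite{Leung}.

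These results leave open whether the two lists contain all complemented subspaces. The hypothesis of an unconditional basis cannot be dropped on general grounds: Acuaviva \cite{Acu} has constructed complemented subspaces without one in certain $\ell_2$-sums of finite-dimensional $\ell_p$-spaces. Our first theorem shows that both lists are nevertheless complete.

\begin{maintheorem}\label{thm:A}
Let the scalar field be $\R$ or $\C$.
\begin{enumerate}
\item Every infinite-dimensional complemented subspace of $c_0(\ell_1)$ is isomorphic to exactly one of
\[
 c_0,\quad \ell_1,\quad c_0\oplus\ell_1,\quad F,\quad F\oplus\ell_1,\quad c_0(\ell_1).
\]
\item Every infinite-dimensional complemented subspace of $\ell_1(c_0)$ is isomorphic to exactly one of
\[
 c_0,\quad \ell_1,\quad c_0\oplus\ell_1,\quad G,\quad c_0\oplus G,\quad \ell_1(c_0).
\]
\end{enumerate}
\end{maintheorem}

Now put $X=c_0(\ell_1)\oplus\ell_1(c_0)$. Direct sums of the spaces in Theorem~\ref{thm:A} give $X$ itself and twelve other complemented subspaces of $X$:
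\begin{equation}\label{eq:twelve}
\begin{gathered}
 c_0,\quad \ell_1,\quad F,\quad G,\quad c_0(\ell_1),\quad \ell_1(c_0),\\
 c_0\oplus\ell_1,\quad F\oplus\ell_1,\quad c_0\oplus G,\quad F\oplus G,\quad
 c_0(\ell_1)\oplus G,\quad F\oplus\ell_1(c_0).
\end{gathered}
\end{equation}
The theorem of Edelstein and Wojtaszczyk suggests that there should be no more. This is true over $\R$ and false over $\C$.

\begin{maintheorem}\label{thm:B}
Let $X=c_0(\ell_1)\oplus\ell_1(c_0)$.
\begin{enumerate}
\item Over $\R$, every infinite-dimensional complemented subspace of $X$ is isomorphic to exactly one space in the list formed by \eqref{eq:twelve} and $X$.
\item Over $\C$, there are complemented subspaces $Y_n$ of $X$, for $n\in\Z$, such that
\[
 Y_0=X,\qquad Y_m\oplus Y_n\cong Y_{m+n}\qquad(m,n\in\Z).
\]
Every infinite-dimensional complemented subspace of $X$ is isomorphic to exactly one space in the list formed by \eqref{eq:twelve} and $(Y_n)_{n\in\Z}$.
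\end{enumerate}
\end{maintheorem}

Comparing the two fields identifies the additional spaces. We write $\overline Z$ for the complex conjugate of a complex Banach space $Z$.

\begin{maincorollary}\label{cor:C}
The spaces $Y_n$ have the following properties.
\begin{enumerate}
\item $\overline{Y_n}\cong Y_{-n}$. If $n\neq0$, then $Y_n$ has no unconditional basis and is not isomorphic to a complex Banach lattice.
\item A complex Banach space is real-linearly isomorphic to the real space $X$ if and only if it is isomorphic to some $Y_n$. Thus the real space $X$ has exactly $\aleph_0$ complex structures up to isomorphism.
\end{enumerate}
\end{maincorollary}

Spaces not isomorphic to their conjugates were constructed by Bourgain \cite{Bou86} and Kalton \cite{Kal}, and a space with $\aleph_0$ complex structures by Cuellar Carrera \cite{Cue}. Corollary~\ref{cor:C} finds both phenomena in a classical sequence space.

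Call $Y$ a \emph{companion} of $W$ if each of the two spaces is isomorphic to a complemented subspace of the other. The Schroeder--Bernstein problem asked whether companions must be isomorphic. It was answered negatively by Gowers \cite{Gow}, and Gowers and Maurey \cite{GM} used $K$-theory to construct a further counterexample. The spaces $Y_n$ are precisely the companions of $X$, and this part of the classification extends to every depth. Over a field $\K\in\{\R,\C\}$, define
\[
 U_0=V_0=\K,\qquad U_{d+1}=c_0(V_d),\qquad V_{d+1}=\ell_1(U_d),\qquad X_d=U_d\oplus V_d,
\]
so that $X_1=c_0\oplus\ell_1$ and $X_2=X$.

\begin{maintheorem}\label{thm:D}
For $d\geq1$, the isomorphism classes of companions of $X_d$ form a group under direct sum. Over $\C$, this group is $\Z$ for even $d$ and trivial for odd $d$. Over $\R$, it is $\Z$ for $d\equiv0,4\pmod 8$, it is $\Z/2\Z$ for $d\equiv6,7\pmod 8$, and it is trivial otherwise.
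\end{maintheorem}

For example, the real space $X_6$ has a complemented subspace isomorphic to its cube but not to its square. We do not classify the remaining complemented subspaces of $X_d$ when $d\geq3$.

\subsection*{Idea of the proof and organisation}

Section~\ref{sec:prelim} fixes the notation and states the facts from $K$-theory that we use. The proof then has an analytic step and a topological step.

The analytic step occupies Section~\ref{sec:reduction}. We show that an operator on one of the six spaces in the first row of \eqref{eq:twelve} either factors the identity, or has a square which approximately factors through smaller spaces. For $F$ and $G$ this rests on a martingale argument, Lemma~\ref{lem:partition}. Removing the six spaces one at a time, we find in Theorem~\ref{thm:companion} that every infinite-dimensional complemented subspace of $X$ is a companion of exactly one of thirteen spaces $W$.

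Pe\l czy\'nski's decomposition method does not finish the proof, since $W$ may have both a $c_0$-sum and an $\ell_1$-sum as summands. The companions of $W$ are instead parametrised by $K_0(\B(W))$, which we compute in Section~\ref{sec:K} by a Mayer--Vietoris argument. The operator algebras of $U_{d+1}$ and $V_{d+1}$ have trivial $K$-theory, and every operator from the first space to the second approximately factors through $X_d$. Each increase in depth therefore shifts the $K$-groups by one degree, and
\[
 K_0(\B(X_d))\cong K_{-d}(\K).
\]
For $d=1$ this shift goes back to Douady's disconnected general linear group \cite{Dou} and to the computations of Laustsen \cite{Lau}. For $d=2$ it separates the two fields, because $K_{-2}(\R)=0$ and $K_{-2}(\C)=\Z$. Section~\ref{sec:final} combines the two steps.

\section{Preliminaries and notation}\label{sec:prelim}

Until Section~\ref{sec:final}, the field $\K$ may be either $\R$ or $\C$. Standard facts about sequence spaces can be found in \cite{LT}.

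\subsection{Sums and factorisation}

We denote by $\B(Y,Z)$ the space of bounded operators from $Y$ to $Z$, and by $B_Y$ the closed unit ball of $Y$. We write $Y\prec Z$ if $Y$ is isomorphic to a complemented subspace of $Z$. An operator $T$ \emph{factors $I_Z$ with constant $C$} if $I_Z=bTa$ for some operators $a,b$ with $\norm a\norm b\leq C$.

For a Banach space $S$, let $\G_S(Y,Z)$ be the norm closure of the set of operators from $Y$ to $Z$ which factor through some finite power $S^m$. These spaces form an operator ideal. Since operators close to the identity are invertible,
\begin{equation}\label{eq:identity}
 I_Y\in\G_S\quad\Longrightarrow\quad Y\prec S^m\text{ for some }m.
\end{equation}

On a $c_0$-sum or an $\ell_1$-sum of spaces $(E_j)_{j\in\N}$, the projection onto the summands with $j\in B$ is denoted by $P_B$. We abbreviate $P_{(n,\infty)}$ to $P_{>n}$ and put $P_{\leq n}=I-P_{>n}$. On the scalar spaces $c_0$ and $\ell_1$ we write $p_n$ for $P_{\leq n}$.

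\subsection{The six basic spaces}\label{sec:basic}

Put $U=c_0(\ell_1)$ and $V=\ell_1(c_0)$. We call $c_0,\ell_1,F,G,U,V$ the \emph{basic spaces}, and give them the partial order generated by
\[
 c_0<F<U,\qquad \ell_1<G<V,\qquad \ell_1<U,\qquad c_0<V.
\]
Clearly $E<E'$ implies $E\prec E'$. Each of $c_0,F,U$ is isomorphic to its own $c_0$-sum, and each of $\ell_1,G,V$ to its own $\ell_1$-sum. For $F$ and $G$ this follows from Pe\l czy\'nski's decomposition method, because $c_0(F)\prec F$ and $\ell_1(G)\prec G$. In particular every basic space $E$ is isomorphic to its square, so
\begin{equation}\label{eq:absorb}
 E\prec Y\quad\Longrightarrow\quad Y\cong Y\oplus E.
\end{equation}

A set $\cS$ of basic spaces is a \emph{lower set} if $E<E'\in\cS$ implies $E\in\cS$. We put $W_{\cS}=\bigoplus_{E\in\cS}E$. There are thirteen nonempty lower sets. By \eqref{eq:absorb}, the corresponding spaces $W_{\cS}$ are isomorphic to $X$ and the twelve spaces in \eqref{eq:twelve}.

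\subsection{\texorpdfstring{$K$}{K}-theory}

We use the topological $K$-groups $K_n(\cA)$, $n\in\Z$, of a Banach algebra $\cA$ over $\K$. See \cite{Bla} for the complex theory and \cite{Sch,Wood} for the real theory. We need the following standard facts.

The functors $K_n$ are homotopy invariant and additive. They are unaffected by passage to matrix algebras and by conjugation with invertible elements. A closed ideal $\cJ\subseteq\cA$ gives a natural long exact sequence
\[
 \cdots\to K_n(\cJ)\to K_n(\cA)\to K_n(\cA/\cJ)\xrightarrow{\ \partial\ }K_{n-1}(\cJ)\to\cdots.
\]
For unital $\cA$, the group $K_0(\cA)$ is the Grothendieck group of equivalence classes of idempotent matrices over $\cA$. For any $\cJ$, the group $K_1(\cJ)$ consists of the stable homotopy classes of invertible matrices of the form $1+c$, where $c$ has entries in $\cJ$. For the sphere $\mathbb S^k$ there is a natural isomorphism
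\begin{equation}\label{eq:sphere}
 K_1(C(\mathbb S^k,\cJ))\cong K_1(\cJ)\oplus K_{k+1}(\cJ).
\end{equation}
By Bott periodicity, the functors $K_n$ have period $2$ over $\C$ and period $8$ over $\R$. Their values on the scalar fields are
\begin{equation}\label{eq:bott}
\begin{array}{c|cccccccc}
 n\bmod 8&0&1&2&3&4&5&6&7\\ \hline
 K_n(\C)&\Z&0&\Z&0&\Z&0&\Z&0\\
 K_n(\R)&\Z&\Z/2\Z&\Z/2\Z&0&\Z&0&0&0
\end{array}
\end{equation}

\subsection{Probability conventions}

Throughout, $(\sigma_m)$ are independent random signs. The inequalities of Khintchine and Minkowski give, for $y_1,\dots,y_k\in\ell_1$,
\begin{equation}\label{eq:cotype}
 \sum_{m=1}^k\norm{y_m}_1^2\leq3\Bigl(\E\Bigl\|\sum_{m=1}^k\sigma_my_m\Bigr\|_1\Bigr)^2.
\end{equation}
If $d_1,\dots,d_k$ are real martingale differences with mean zero and $|d_m|\leq2$, and $\psi_1,\dots,\psi_k$ belong to a normed space, then
\begin{equation}\label{eq:martingale}
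 \E\Bigl\|\sum_{m=1}^kd_m\psi_m\Bigr\|\leq2\,\E\Bigl\|\sum_{m=1}^k\sigma_m\psi_m\Bigr\|.
\end{equation}
To see this familiar comparison, recall that a convex function on $[-2,2]$ lies below its chord. Conditioning on the past, we may therefore replace $d_k$ by an independent variable $2\sigma_k$ without decreasing the expectation. We then do the same for $d_{k-1},\dots,d_1$.

\section{Reduction to thirteen spaces}\label{sec:reduction}

To each basic space $E$ we attach a smaller space $E^-$:
\[
 U^-=\ell_1\oplus F,\quad V^-=c_0\oplus G,\quad F^-=c_0,\quad G^-=\ell_1,\quad c_0^-=\ell_1^-=\K.
\]
Most of this section is devoted to the following statement.

\begin{proposition}\label{prop:reduction}
Let $E$ be a basic space. If $T\in\B(E)$ does not factor $I_E$, then $T^2\in\G_{E^-}$.
\end{proposition}

\subsection{A selection principle}

Let $E\in\{U,F,V,G\}$, with its natural summands $E_j$, and let $T\in\B(E)$. If $E$ is a $c_0$-sum, let $T_i\colon E\to E_i$ be the $i$th row of $T$, and put $T_{i,B}=T_iP_B$. If $E$ is an $\ell_1$-sum, let $T_i\colon E_i\to E$ be the $i$th column, and put $T_{i,B}=P_BT_i$. For disjoint sets $B_l\subseteq\N$,
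\begin{equation}\label{eq:lines}
 \sum_l\norm{T_{i,B_l}}^2\leq3\norm T^2.
\end{equation}
In the first case, apply \eqref{eq:cotype} to the images under $T_i$ of unit vectors supported on the sets $B_l$. In the second case, do the same for $T_i^*$. Since $\norm{T_{i,(n,\infty)}}=\lim_m\norm{T_{i,(n,m]}}$, it follows that
\begin{equation}\label{eq:tails}
 \lim_{n\to\infty}\norm{T_{i,(n,\infty)}}=0\qquad(i\in\N).
\end{equation}

\begin{lemma}\label{lem:selection}
Let $(Z_k)$ be nonzero Banach spaces and let $C>0$. Suppose that for all $k,n\in\N$ there is $i$ such that $T_{i,(n,\infty)}$ factors $I_{Z_k}$ with constant $C$. Then, for some infinite $N\subseteq\N$, the operator $T$ factors the identity of $\bigoplus_{k\in N}Z_k$, where the sum is of the same kind as $E$.
\end{lemma}

\begin{proof}
We recursively choose indices $i_1<i_2<\cdots$, successive finite intervals $B_1,B_2,\dots$ and operators $a_k,b_k$ such that
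\[
 b_kT_{i_k,B_k}a_k=I_{Z_k},\qquad\norm{a_k}\leq1,\qquad\norm{b_k}\leq2C.
\]
At step $k$, take $n$ beyond $B_{k-1}$ and so large that $\norm{T_{i,(n,\infty)}}<1/C$ for all $i\leq i_{k-1}$. The index $i_k$ given by the hypothesis then exceeds $i_{k-1}$. By \eqref{eq:tails} and a Neumann series, $(n,\infty)$ can be replaced by a finite interval at the cost of a factor two.

The operators $a_k$ and $b_k$ act on disjoint sets of summands, so they combine into bounded operators $a\colon\bigoplus_kZ_k\to E$ and $b\colon E\to\bigoplus_kZ_k$. The diagonal entries of $bTa$ are identities. Read the matrix of $bTa$ by rows for a $c_0$-sum and by columns for an $\ell_1$-sum. The $l$th entry of its $k$th line has norm at most $t_{kl}=2C\norm{T_{i_k,B_l}}$.

By \eqref{eq:lines}, the sequences $(t_{kl})_l$ are uniformly bounded in $\ell_2$. Along a subsequence of indices $k$ they converge coordinatewise to some $(t_l)\in\ell_2$. Within this subsequence, choose $k_1<k_2<\cdots$ so that
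\[
 t_{k_r}<2^{-r-1},\qquad t_{k_sk_r}<2^{-r-1},\qquad t_{k_rk_s}<2^{-s-1}\qquad(s<r).
\]
Let $N=\{k_1,k_2,\dots\}$. In the compression of $bTa$ to $\bigoplus_{k\in N}Z_k$, the norms of the off-diagonal entries of each line have sum at most $1/2$. The compression is thus within $1/2$ of the identity, and is invertible.
\end{proof}

\subsection{Infinite-dimensional summands}

We need two classical facts with uniform constants.

\begin{lemma}\label{lem:classical}
Let $Z$ be a separable Banach space and let $\eps>0$.
\begin{enumerate}
\item If $R\colon Z\to\ell_1$ satisfies $\norm{(I-p_m)R}>\eps$ for all $m$, then $R$ factors $I_{\ell_1}$ with constant $8/\eps$.
\item If $R\colon c_0\to Z$ satisfies $\norm{R(I-p_m)}>\eps$ for all $m$, then $R$ factors $I_{c_0}$ with constant $8/\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose $x_m\in B_Z$ with $\norm{(I-p_m)Rx_m}>\eps$, and pass to a subsequence along which $Rx_m$ converges coordinatewise. Suitable half-differences $z_r\in B_Z$ of its terms satisfy $\norm{Rz_r}\geq\eps/3$ and $Rz_r\to0$ coordinatewise. After a further extraction, there are disjoint finite sets $A_r$ such that $Rz_r$ has mass at most $\eps/12$ outside $A_r$. Let $ae_r=z_r$. Let the $r$th coordinate of $b\colon\ell_1\to\ell_1$ be a norm-one functional which is supported on $A_r$ and norms $1_{A_r}Rz_r$. Then $a$ and $b$ are contractions. The diagonal entries of $bRa$ are at least $\eps/4$, and its off-diagonal part has norm at most $\eps/12$. Hence $\norm{(bRa)^{-1}}\leq6/\eps$.

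For (ii), choose successive blocks $x_r\in B_{c_0}$ with $\norm{Rx_r}>\eps$. The sequence $(Rx_r)$ is weakly null, so we may assume that it is basic with constant at most $2$. The map $Rx_r\mapsto e_r$ into $c_0$ has norm at most $4/\eps$. By Sobczyk's theorem it extends to $b\colon Z\to c_0$ with $\norm b\leq8/\eps$. Take $ae_r=x_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction} for $c_0,\ell_1,U,V$]
In these cases $T$ itself belongs to $\G_{E^-}$. For $c_0$ and $\ell_1$ this is immediate from Lemma~\ref{lem:classical}.

Let $E=U$ and $\eps>0$. By Lemma~\ref{lem:selection} with $Z_k=\ell_1$, there is $n$ such that no $T_{i,(n,\infty)}$ factors $I_{\ell_1}$ with constant $8/\eps$. Lemma~\ref{lem:classical}(i) gives $m_1<m_2<\cdots$ with $\norm{(I-p_{m_i})T_{i,(n,\infty)}}\leq\eps$ for every $i$. With $D=\diag(p_{m_i})$, we obtain
\[
 \norm{T-TP_{\leq n}-DTP_{>n}}\leq\eps.
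\]
Here $P_{\leq n}$ factors through $\ell_1$ and $D$ factors through $F$.

For $E=V$, the same argument with $Z_k=c_0$ and Lemma~\ref{lem:classical}(ii) gives
\[
 \norm{T-P_{\leq n}T-P_{>n}TD}\leq\eps,
\]
where now $P_{\leq n}$ factors through $c_0$ and $D$ factors through $G$.
\end{proof}

\subsection{Lattice bounds and partitions}

An operator $R\colon Z\to\ell_1$ is \emph{$(\eps,M)$-dominated} if there is $g\geq0$ in $\ell_1$ such that
\[
 \norm g_1\leq M,\qquad\norm{(|Rx|-g)^+}_1\leq\eps\quad(x\in B_Z).
\]
In that case
\begin{equation}\label{eq:adjoint}
 \norm{R^*\phi}\leq\langle g,|\phi|\rangle+\eps\norm\phi_\infty\qquad(\phi\in\ell_\infty).
\end{equation}
The next lemma is a form of the first dichotomy theorem of \cite{LOSZ}. We include a proof which covers both fields.

\begin{lemma}\label{lem:dichotomy}
For $0<\eps<1$ and $k\in\N$ there is $M$ such that every contraction $R\colon Z\to\ell_1$ either is $(\eps,M)$-dominated or factors $I_{\ell_1^k}$ with constant $4/\eps$.
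\end{lemma}

\begin{proof}
Take an integer $M$ with $\eps M/2>1+4k^2/\eps$, and suppose that $R$ is not $(\eps,M)$-dominated. We can choose $x_1,\dots,x_M\in B_Z$ so that the vectors $f_m=Rx_m$ satisfy
\[
 \bigl\|(|f_m|-\max_{l<m}|f_l|)^+\bigr\|_1>\eps.
\]
Summing gives $\norm{\max_m|f_m|}_1>\eps M$. Hence there are disjoint sets $A_m$ with $\sum_m\norm{1_{A_m}f_m}_1>\eps M$. The set $L$ of indices for which $\norm{1_{A_m}f_m}_1\geq\eps/2$ has at least $\eps M/2$ elements.

For a uniformly random $k$-element subset $L'$ of $L$,
\[
 \E\sum_{\substack{l,m\in L'\\l\neq m}}\norm{1_{A_l}f_m}_1\leq\frac{k(k-1)}{|L|-1}<\frac\eps4.
\]
Fix $L'$ for which the sum is less than $\eps/4$. Define contractions $a,b$ from the vectors $x_m$ and the sets $A_m$, $m\in L'$, as in Lemma~\ref{lem:classical}(i). Then $bRa$ is an operator on $\ell_1^k$ with $\norm{(bRa)^{-1}}\leq4/\eps$.
\end{proof}

Domination gives a nonlinear approximation of $Rx$ by a bounded vector. The following lemma makes this approximation linear when two dominated operators are composed. It is related to Bourgain's theorem on the Dunford--Pettis property of spaces of $L_1$-valued continuous functions \cite{Bou81}. The successive refinement of partitions follows the usual pattern of weak regularity lemmas \cite{FK}.

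\begin{lemma}\label{lem:partition}
Let $H$ be the $c_0$-sum or the $\ell_\infty$-sum of the spaces $\ell_1^j$. Let $\Theta$ be a contraction on $H$, with rows $\Theta_i\colon H\to\ell_1^i$. Suppose that $\norm{\Theta_iP_{>n}}\to0$ as $n\to\infty$ for each $i$, and that for every $\delta>0$ there is $M(\delta)$ such that all rows are $(\delta,M(\delta))$-dominated.

Then for every $\eps>0$ there is $r\in\N$ with the following property. For each $i$ there is a contractive projection $Q=\diag(Q_1,\dots,Q_N,0,0,\dots)$ on $H$ such that every $Q_j$ has rank at most $r$ and
\[
 \norm{\Theta_i\Theta-\Theta_iQ\Theta}\leq5\eps.
\]
\end{lemma}

\begin{proof}
Put $M=M(\eps)+1$, $\delta=\eps/(4M)$ and $M'=M(\delta)$. Fix an integer $k>(4MM'/\eps)^2$ and let $r=2^k$.

Fix $i$, write $R=\Theta_i$, and choose $N$ with $\norm{RP_{>N}}\leq\eps$. For $j\leq N$, choose a strictly positive $g_j\in\ell_1^j$ of norm $M$ which dominates $\Theta_j$ with error $\eps$. Give $\Omega_j=\{1,\dots,j\}$ the probability measure $\mu_j=g_j/M$.

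We construct partitions $\cF_j^m$ of $\Omega_j$, starting with the trivial partitions $\cF_j^0$. At step $m$ we look for functions $f_j^m\colon\Omega_j\to\{-1,1\}$, $j\leq N$, such that
\begin{equation}\label{eq:step}
 \bigl\|R\bigl((g_jd_j^m)_{j\leq N}\bigr)\bigr\|>\eps,
 \qquad\text{where}\quad d_j^m=f_j^m-\E_{\mu_j}(f_j^m\mid\cF_j^{m-1}).
\end{equation}
If there are none, we stop. Otherwise, let $\cF_j^m$ be generated by $\cF_j^{m-1}$ and $f_j^m$. For each $j$, the functions $d_j^m$ are martingale differences bounded by $2$.

Suppose that $k$ steps can be completed. Choose norm-one functionals $\phi_m\in\ell_\infty^i$ which norm the vectors in \eqref{eq:step}, and let $\psi_j^m\in\ell_\infty^j$ be the restriction of $R^*\phi_m$ to the $j$th summand. Then
\begin{align*}
 k\eps
 &<M\sum_{j\leq N}\int_{\Omega_j}\sum_{m=1}^kd_j^m(\omega)\psi_j^m(\omega)\,d\mu_j(\omega)
 \leq M\sum_{j\leq N}\int_{\Omega_j}\Bigl\|\sum_{m=1}^kd_j^m(\omega)\psi_j^m\Bigr\|_\infty d\mu_j(\omega)\\
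 &\leq2M\sum_{j\leq N}\E\Bigl\|\sum_{m=1}^k\sigma_m\psi_j^m\Bigr\|_\infty
 \leq2M\,\E\Bigl\|R^*\sum_{m=1}^k\sigma_m\phi_m\Bigr\|
 \leq2M(M'\sqrt k+\delta k).
\end{align*}
The second line uses, in order, \eqref{eq:martingale}, the fact that the dual of a finite $\ell_\infty$-sum is an $\ell_1$-sum, and \eqref{eq:adjoint} together with the coordinatewise bound $\E|\sum_m\sigma_m\phi_m|\leq\sqrt k$. By the choice of $\delta$ and $k$, the last expression is less than $k\eps$. This is a contradiction.

The construction therefore stops, with partitions $\cF_j$ having at most $r$ cells. Define
\[
 Q_jy=g_j\,\E_{\mu_j}(y/g_j\mid\cF_j)\qquad(y\in\ell_1^j).
\]
This is a contractive projection of rank at most $r$. Let $y=(y_j)_{j\leq N}$ satisfy $|y_j|\leq g_j$ for all $j$. The real and imaginary parts of $(y_j/g_j)_{j\leq N}$ are convex combinations of families of sign functions. The stopping rule thus gives $\norm{R(I-Q)y}\leq2\eps$.

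Finally, for $x\in B_H$ we can write $P_{\leq N}\Theta x=y+z$, with $y$ as above and $\norm z\leq\eps$. Consequently
\[
 \norm{R(I-Q)\Theta x}\leq\norm{RP_{>N}\Theta x}+\norm{R(I-Q)y}+\norm{R(I-Q)z}\leq5\eps.\qedhere
\]
\end{proof}

\subsection{Finite-dimensional summands}

\begin{proof}[Proof of Proposition~\ref{prop:reduction} for $F,G$]
We may assume that $\norm T\leq1$. If $E=F$, put $H=F$ and $\Theta=T$. If $E=G$, put $H=G^*$ and $\Theta=T^*$. The rows of $\Theta$ are $T_i$ and $T_i^*$, respectively, so \eqref{eq:tails} gives the first hypothesis of Lemma~\ref{lem:partition}.

To check the second, let $0<\delta<1$. Take $Z_k=\ell_1^k$ if $E=F$, and $Z_k=\ell_\infty^k$ if $E=G$. For every infinite $N$ we have $E\prec\bigoplus_{k\in N}Z_k$. By Lemma~\ref{lem:selection}, there are therefore $k$ and $n$ such that no $T_{i,(n,\infty)}$ factors $I_{Z_k}$ with constant $4/\delta$. It follows that no $\Theta_iP_{>n}$ factors $I_{\ell_1^k}$ with this constant. For $E=G$ we use here that every operator from $\ell_1^k$ into $G^*$ is an adjoint.

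By Lemma~\ref{lem:dichotomy}, the operators $\Theta_iP_{>n}$ are $(\delta,M_0)$-dominated, with $M_0$ independent of $i$. For $x\in B_H$ we also have $|\Theta_iP_{\leq n}x|\leq\sum_e|\Theta_ie|$, where $e$ runs through the at most $n^2$ unit vectors in the first $n$ summands. Thus every row is $(\delta,M_0+n^2)$-dominated.

Now fix $\eps>0$ and apply Lemma~\ref{lem:partition}. For each $i$, the range of the corresponding $Q$ is a finite $\ell_\infty$-sum of spaces of dimension at most $r$. Auerbach bases give an isomorphism $w$ from this range onto some $\ell_\infty^{s_i}$, with $\norm w\leq1$ and $\norm{w^{-1}}\leq r$. Setting $u_i=wQ\Theta$ and $v_i=\Theta_iw^{-1}$, we have
\begin{equation}\label{eq:rows}
 \norm{u_i}\leq1,\qquad\norm{v_i}\leq r,\qquad\norm{\Theta_i\Theta-v_iu_i}\leq5\eps.
\end{equation}

If $E=G$, each $u_i$ is weak$^*$ continuous. Taking preadjoints in \eqref{eq:rows}, we approximate the $i$th column of $T^2$ within $5\eps$ by an operator factoring through $\ell_1^{s_i}$. The factors are bounded uniformly in $i$. They combine to give an operator within $5\eps$ of $T^2$ which factors through $(\bigoplus_i\ell_1^{s_i})_{\ell_1}=\ell_1$.

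If $E=F$, then $\norm{T_iTP_{\leq n}}\to0$ as $i\to\infty$ for each $n$, because $P_{\leq n}$ has finite rank. Choose integers $n_i\geq0$ tending to infinity with $\norm{T_iTP_{\leq n_i}}\leq\eps$. The formula $ux=(u_iP_{>n_i}x)_i$ defines an operator from $F$ into $(\bigoplus_i\ell_\infty^{s_i})_{c_0}=c_0$, and
\[
 \norm{T^2-\diag(v_i)u}\leq6\eps.
\]
Since $\eps$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Complemented subspaces as companions}

The next observation describes how a $c_0$-sum and an $\ell_1$-sum interact. It will be used both to distinguish the thirteen spaces and to compute their $K$-theory.

\begin{lemma}\label{lem:cross}
For every operator $T\colon(\bigoplus_jA_j)_{c_0}\to(\bigoplus_jA_j')_{\ell_1}$, we have $\norm{P_{>n}TP_{>n}}\to0$. Consequently, if $A_j\prec S$ and $A_j'\prec S$ for all $j$, then $T\in\G_S$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps>0$, disjoint finite intervals $B_l$ and unit vectors $x_l$ supported on $B_l$ with $\norm{P_{B_l}Tx_l}>\eps$. For every $k$,
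\[
 \norm T\geq\sum_{l=1}^k\E\Bigl\|P_{B_l}T\sum_{m=1}^k\sigma_mx_m\Bigr\|
 \geq\sum_{l=1}^k\norm{P_{B_l}Tx_l}>k\eps,
\]
which is impossible. For the second assertion, note that $T-P_{>n}TP_{>n}=TP_{\leq n}+P_{\leq n}TP_{>n}$ factors through $S^{2n}$.
\end{proof}

\begin{lemma}\label{lem:distinct}
If $E$ is a basic space, $\cS$ is a lower set and $E\prec W_{\cS}$, then $E\in\cS$.
\end{lemma}

\begin{proof}
Considering the largest lower set which omits $E$, we must exclude the six relations
\[
 c_0\prec G,\quad\ell_1\prec F,\quad F\prec V,\quad G\prec U,\quad U\prec F\oplus V,\quad V\prec U\oplus G.
\]
The space $G$ has the Schur property and $F$ has separable dual. Hence $c_0$ does not embed into $G$, and $\ell_1$ does not embed into $F$.

By Lemma~\ref{lem:cross}, $\B(F,V)\subseteq\G_{c_0}$ and $\B(U,G)\subseteq\G_{\ell_1}$. In view of \eqref{eq:identity}, the third relation would give $F\prec c_0$ and the fourth would give $G\prec\ell_1$. As $F^*=G$, both would embed $G$ into $\ell_1$. This contradicts \eqref{eq:cotype}, since $G$ contains every $\ell_\infty^n$ isometrically.

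Suppose that $(J_1,J_2)\colon U\to F\oplus V$ is an isomorphic embedding. By Lemma~\ref{lem:cross}, for large $n$ the operator $(J_1,P_{\leq n}J_2)$ is bounded below on the $(n+1)$st summand of $U$. This embeds $\ell_1$ into $F\oplus c_0\cong F$, which is impossible.

Finally, suppose that $I_V=R_1J_1+R_2J_2$, where $R_1\colon U\to V$ and $R_2\colon G\to V$. Choose $n$ with $\norm{P_{>n}R_1P_{>n}}\norm{J_1}<1/2$. Then $(P_{\leq n}J_1,J_2)$ is bounded below on the $(n+1)$st summand of $V$. This embeds $c_0$ into $\ell_1\oplus G\cong G$, which is also impossible.
\end{proof}

\begin{theorem}\label{thm:companion}
Every infinite-dimensional complemented subspace $Y$ of $X$ is a companion of $W_{\cS}$ for exactly one nonempty lower set $\cS$.
\end{theorem}

\begin{proof}
Choose a lower set $\cS$ which is minimal subject to $Y\prec W_{\cS}$. Let $E$ be a maximal element of $\cS$, and suppose that $E\not\prec Y$. Put $W'=\K\oplus W_{\cS\setminus\{E\}}$, so that $E^-\prec W'$. We can write
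\[
 I_Y=RJ+C,\qquad J\colon Y\to E,\quad R\colon E\to Y,\quad C\in\G_{W'}.
\]
The operator $JR$ factors through $Y$, so it does not factor $I_E$. Proposition~\ref{prop:reduction} gives $(JR)^2\in\G_{W'}$. Every term in the expansion of $(RJ+C)^3$ either contains $C$ or equals $R(JR)^2J$. Hence $I_Y\in\G_{W'}$, and $Y\prec(W')^m$ for some $m$.

If $\cS=\{E\}$, this makes $Y$ finite-dimensional. Otherwise $(W')^m\cong W_{\cS\setminus\{E\}}$, contrary to minimality. Thus every maximal element of $\cS$, and so every element, is isomorphic to a complemented subspace of $Y$. Now \eqref{eq:absorb} gives $Y\cong Y\oplus W_{\cS}$. Uniqueness follows from Lemma~\ref{lem:distinct}.
\end{proof}

\section{\texorpdfstring{$K$}{K}-theory of the operator algebras}\label{sec:K}

\subsection{Companions and infinite sums}

The first two lemmas are standard in the $K$-theory of operator algebras on Banach spaces; compare \cite{GM,Lau}.

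\begin{lemma}\label{lem:K0}
If $W\cong W\oplus W$, then the isomorphism classes of companions of $W$ form a group under direct sum, and this group is isomorphic to $K_0(\B(W))$. Its neutral element is the class of $W$.
\end{lemma}

\begin{proof}
Two idempotent matrices over $\B(W)$ are equivalent exactly when their ranges are isomorphic. Thus $K_0(\B(W))$ is the Grothendieck group of isomorphism classes of spaces $Y\prec W$, and $[W]=0$. Passing to a complement changes the sign of $[Y]$. Every element is therefore of the form $[Y]=[Y\oplus W]$, and $Y\oplus W$ is a companion of $W$.

If $[Y]=[Y']$, then $Y\oplus W^m\cong Y'\oplus W^m$ for some $m$. When $Y$ and $Y'$ are companions of $W$, they absorb $W^m$ as in \eqref{eq:absorb}. Hence $Y\cong Y'$.
\end{proof}

\begin{lemma}\label{lem:swindle}
If $A\cong c_0(A)$ or $A\cong\ell_1(A)$, then $K_n(\B(A))=0$ for all $n$.
\end{lemma}

\begin{proof}
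Identifying $A$ with its infinite sum, define an endomorphism $\varphi$ of $\B(A)$ by $\varphi(T)=\diag(T,T,\dots)$. An isomorphism from $A\oplus A$ onto $A$ intertwines $\mathrm{id}\oplus\varphi$ and $\varphi$. On $K$-groups this gives $\mathrm{id}+\varphi_*=\varphi_*$, so the identity map is zero.
\end{proof}

\subsection{Ideals generated by a projection}

The next lemma is an instance of Morita invariance, which is treated for complex Banach algebras in \cite{Par}. We give a direct proof valid over both fields.

\begin{lemma}\label{lem:morita}
Let $e$ be an idempotent in a unital Banach algebra $\cA$, and let $\cJ$ be the closed ideal generated by $e$. The inclusion $e\cA e\to\cJ$ induces isomorphisms on all $K$-groups.
\end{lemma}

\begin{proof}
It is enough to treat $K_1$. Indeed, the constant function $e$ generates the closed ideal $C(\mathbb S^k,\cJ)$ of $C(\mathbb S^k,\cA)$, so \eqref{eq:sphere} and periodicity then give the other degrees.

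The products $ab$, where $a$ is a rectangular matrix over $\cA e$ and $b$ is one over $e\cA$, form a dense linear subspace of $M_m(\cJ)$. If $1+ab$ is invertible, then so is $1+ba$, with inverse $1-b(1+ab)^{-1}a$. Hence $1+ba$ defines an element of $K_1(e\cA e)$. The identity
\[
 \begin{pmatrix}1&-a\\0&1\end{pmatrix}
 \begin{pmatrix}1+ab&0\\0&1\end{pmatrix}
 \begin{pmatrix}1&0\\b&1\end{pmatrix}
 =
 \begin{pmatrix}1&0\\b&1\end{pmatrix}
 \begin{pmatrix}1&0\\0&1+ba\end{pmatrix}
 \begin{pmatrix}1&-a\\0&1\end{pmatrix}
\]
shows that $[1+ab]=[1+ba]$ in $K_1(\cJ)$. This proves surjectivity.

For injectivity, let $c\in M_m(e\cA e)$ and suppose that a path of invertible elements of $1+M_m(\cJ)$ joins $1$ to $1+c$. We may take the path to be polygonal, with vertices $1+a_sb_s$ of the above form. At the last vertex we use the factorisation $c=c\cdot(e1_m)$. Stack the matrices $b_s$ into a single matrix $b$, with $e1_m$ as its first block. The path then has the form $1+a(t)b$, where $a(t)$ is continuous, $a(0)=0$ and $a(1)=(c,0,\dots,0)$.

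Now $1+ba(t)$ is a path of invertible matrices with $ba(t)$ over $e\cA e$. It starts at $1$ and ends at a block triangular matrix with diagonal $(1+c,1)$. Therefore $[1+c]=0$ in $K_1(e\cA e)$.
\end{proof}

\subsection{A Mayer--Vietoris argument}

\begin{theorem}\label{thm:MV}
Let $A$, $A'$ and $S$ be Banach spaces such that:
\begin{enumerate}
\item all $K$-groups of $\B(A)$ and $\B(A')$ vanish;
\item $S\prec A$ and $S\prec A'$;
\item every operator from $A$ to $A'$ belongs to $\G_S$.
\end{enumerate}
Then $K_n(\B(A\oplus A'))\cong K_{n-1}(\B(S))$ for every $n\in\Z$.
\end{theorem}

\begin{proof}
Put $\cA=\B(A\oplus A')$. Let $\cJ$, $\cJ_A$ and $\cJ_{A'}$ be the ideals determined by $\G_S$ in $\cA$, $\B(A)$ and $\B(A')$. A projection $e$ of $A$ onto a copy of $S$ generates both $\cJ_A$ and $\cJ$, and in both cases the corner algebra is isomorphic to $\B(S)$. The same holds for $A'$. By Lemma~\ref{lem:morita}, the inclusions $\cJ_A\to\cJ$ and $\cJ_{A'}\to\cJ$ induce isomorphisms on $K$-groups, and $K_n(\cJ)\cong K_n(\B(S))$.

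By (iii), one off-diagonal corner of $\cA/\cJ$ is zero. Multiplying the other corner by $t\in[0,1]$ gives a homotopy of homomorphisms between the identity and the projection onto the diagonal subalgebra
\[
 \B(A)/\cJ_A\oplus\B(A')/\cJ_{A'}.
\]
The inclusion of this subalgebra therefore induces isomorphisms on $K$-groups. By (i), the boundary maps for its two summands are also isomorphisms. We obtain
\[
 K_n(\cA/\cJ)\cong K_{n-1}(\cJ_A)\oplus K_{n-1}(\cJ_{A'}).
\]
By naturality, $\partial\colon K_n(\cA/\cJ)\to K_{n-1}(\cJ)$ corresponds to the sum of the two isomorphisms induced by the inclusions. It is thus surjective in every degree, with kernel isomorphic to $K_{n-1}(\cJ)$. The long exact sequence identifies $K_n(\cA)$ with this kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
For $d\geq0$ we have $U_{d+1}\cong c_0(U_{d+1})$ and $V_{d+1}\cong\ell_1(V_{d+1})$. Induction shows that $U_d$ and $V_d$ are isomorphic to complemented subspaces of both spaces, and hence so is $X_d$. By Lemmas~\ref{lem:swindle} and~\ref{lem:cross}, Theorem~\ref{thm:MV} applies with $A=U_{d+1}$, $A'=V_{d+1}$ and $S=X_d$. Since $\B(X_0)=M_2(\K)$, it follows that
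\[
 K_n(\B(X_d))\cong K_{n-d}(\K)\qquad(n\in\Z,\ d\geq0).
\]
Take $n=0$, and apply Lemma~\ref{lem:K0} and the table \eqref{eq:bott}.
\end{proof}

\section{The classification and complex structures}\label{sec:final}

\subsection{The classification}

\begin{proposition}\label{prop:twelve}
If $W$ is one of the twelve spaces in \eqref{eq:twelve}, then every companion of $W$ is isomorphic to $W$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:K0}, we must show that $K_0(\B(W))=0$. For the six basic spaces this is Lemma~\ref{lem:swindle}. For the others we use Theorem~\ref{thm:MV}, whose third hypothesis is supplied by Lemma~\ref{lem:cross}.

If $W=A\oplus A'$ with $A\in\{c_0,F\}$ and $A'\in\{\ell_1,G\}$, take $S=\K$. This gives $K_0(\B(W))\cong K_{-1}(\K)$, which is zero over both fields. If $W=U\oplus G$, take $S=\ell_1$, and if $W=F\oplus V$, take $S=c_0$. In these two cases $K_{-1}(\B(S))=0$ by Lemma~\ref{lem:swindle}.
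\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:companion} and Proposition~\ref{prop:twelve}, an infinite-dimensional complemented subspace of $X$ is either isomorphic to exactly one space in \eqref{eq:twelve} or a companion of $X$, and not both. Apply Theorem~\ref{thm:D} with $d=2$. Over $\R$, the only companion of $X$ is $X$. Over $\C$, the companions form an infinite cyclic group. Fix a generator, and let $Y_n$ be a complemented subspace of $X$ representing its $n$th multiple, with $Y_0=X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $Y$ be an infinite-dimensional complemented subspace of $U$, and let $\cS$ be the lower set given by Theorem~\ref{thm:companion}. Lemma~\ref{lem:distinct} shows that $\cS\subseteq\{c_0,\ell_1,F,U\}$. There are six nonempty lower sets of this kind, and they correspond to the spaces in (i). Proposition~\ref{prop:twelve} gives $Y\cong W_{\cS}$. For (ii), the same argument gives $\cS\subseteq\{c_0,\ell_1,G,V\}$.
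\end{proof}

\subsection{Complex structures}

We now write $X_{\R}$ and $X_{\C}$ for the real and complex versions of $X$. The complexification of $X_{\R}$ is $X_{\C}$, and the real space underlying $X_{\C}$ is isomorphic to $X_{\R}\oplus X_{\R}\cong X_{\R}$. Recall also that, for any complex Banach space $Z$, the complexification of its underlying real space is isomorphic to $Z\oplus\overline Z$.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
As a real space, $Y_n$ is a companion of $X_{\R}$. By Theorem~\ref{thm:D} it is isomorphic to $X_{\R}$, and complexifying gives
\[
 Y_n\oplus\overline{Y_n}\cong X_{\C}=Y_0.
\]
The space $\overline{Y_n}$ is a companion of $\overline{X_{\C}}\cong X_{\C}$, so $\overline{Y_n}\cong Y_{-n}$. In particular $Y_n\not\cong\overline{Y_n}$ when $n\neq0$. A complex space with an unconditional basis is isomorphic to its conjugate, by conjugation of the coordinates. So is a complex Banach lattice, being a complexification. This proves (i).

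For (ii), we have just seen that each $Y_n$ is real-linearly isomorphic to $X_{\R}$. Conversely, suppose that a complex space $Z$ has this property. Then $Z\oplus\overline Z\cong X_{\C}$, so $Z$ occurs in the list of Theorem~\ref{thm:B}(ii). Each complex space in \eqref{eq:twelve} is real-linearly isomorphic to its real version, which is not isomorphic to $X_{\R}$ by Theorem~\ref{thm:B}(i). Hence $Z\cong Y_n$ for exactly one $n\in\Z$.
\end{proof}

\end{document}
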